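\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,textwidth=6.2in,textheight=8.9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\vr}{\varrho}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
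\newcommand{\cU}{\mathcal U}
\newcommand{\sR}{\mathsf R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sX}{\mathsf X}
\newcommand{\sa}{\mathsf a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Motion and selection of transonic shocks]{Motion and dynamical selection of transonic shocks in 3D rectangular nozzles under small external forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A normal shock can stand anywhere in a flat nozzle. Weng and Yang showed that a small external force and the exit pressure single out positions at which steady transonic shocks exist. We determine how the unsteady three dimensional full Euler flow moves a shock relative to these positions. For an arbitrary smooth potential force of size $\sigma$, a shock placed anywhere in the nozzle remains almost planar on the time scale $1/\sigma$ and travels according to an explicit scalar differential equation, whose rest points are the steady positions. Smooth steady shocks at repelling rest points are nonlinearly unstable. At an attracting rest point, suppose that $c^2-u_1^2$ increases along the nozzle in the linear approximation of the subsonic flow. Then solutions starting anywhere in the basin of attraction exist for all time and converge exponentially to a single steady transonic shock, which in general has no symmetry. The Mach number, the adiabatic exponent and the length of the nozzle are arbitrary. The unforced problem has no spectral gap, and the proof rests on an acoustic energy that is strictly dissipative at the shock and whose variation is computed exactly to first order in the force.
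\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large time behavior of a transonic shock in a flat three dimensional nozzle. The gas is polytropic, it is acted on by a small force $-\si\nabla\Phi$, and it obeys the full Euler equations
\begin{equation}\label{euler}
\begin{cases}
\p_t\rho+\dv(\rho\bm u)=0,\\
\p_t(\rho\bm u)+\dv(\rho\bm u\otimes\bm u)+\nabla p=-\si\rho\nabla\Phi,\\
\p_t(\rho\mathsf e)+\dv\big((\rho\mathsf e+p)\bm u\big)=-\si\rho\bm u\cdot\nabla\Phi .
\end{cases}
\end{equation}
Here $\rho$, $\bm u=(u_1,u_2,u_3)$ and $p$ are the density, velocity and pressure, $\mathsf e=\frac12|\bm u|^2+\frac{p}{(\ga-1)\rho}$ with $\ga>1$, and $c=\sqrt{\ga p/\rho}$ is the sound speed. The incoming flow is supersonic and the pressure is prescribed at the exit. The steady theory produces a list of positions at which a shock can stand. We ask whether the flow takes the shock to one of them, to which one, and by what law.

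\subsection{History and Literature}

The determination of a nozzle shock by the receiver pressure goes back to Courant--Friedrichs \cite{CF}. The multidimensional steady theory has been developed for flat nozzles \cite{ChF,CY} and for divergent ones \cite{LXY,WX}. The flat case is degenerate, since every translate of a normal shock is again a solution. Fang--Xin \cite{FX} resolved this degeneracy for two dimensional, almost flat nozzles by a solvability condition for the shock position, and found that it can have several roots. Weng--Yang \cite{WY} obtained the corresponding condition for three dimensional rectangular nozzles under a small force. They constructed steady shocks near its nondegenerate roots and gave an example with two steady shocks for the same data. The steady equations cannot tell which of these is observed.

The dynamical question has been studied for flows depending on one space variable. Quasi-steady laws of shock motion are classical in engineering; see Kantrowitz \cite{Ka} and Culick--Rogers \cite{CR}. For the quasi one dimensional model, Liu \cite{Liu} showed that standing shocks are stable where the nozzle widens and unstable where it narrows, and Embid--Goodman--Majda \cite{EGM} exhibited multiple steady states. Global stability in finite nozzles was proved by Xin--Yin \cite{XY} for symmetric flows, by Rauch--Xie--Xin \cite{RXX}, and recently by Ohnawa--Suzuki \cite{OS} for flows that also contain a sonic point. See \cite{LRXX} for the Euler--Poisson system and \cite{QWYZ} for time periodic shocks.

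In several dimensions, the local in time theory of shock fronts is due to Majda \cite{Ma}, Blokhin (see \cite{BT}) and M\'etivier \cite{Me}. Fang--Huang--Xiang--Xiao \cite{FHXX} studied the persistence of a normal shock meeting a wall in three dimensional potential flow. Ginsberg--Rodnianski \cite{GR} proved global stability of expanding shocks in an irrotational model. We know of no published result that follows a shock of the multidimensional Euler system through a nozzle over a distance of order one, or that decides between the positions found in \cite{WY}.

\subsection{Problem formulation}

The nozzle is $[0,L]\times[-1,1]^2$, with the slip condition on its walls. As in \cite{WY}, we reflect across the walls, oddly for the normal velocity and evenly for all other quantities. We assume that the reflected data are smooth, and work on $[0,L]\times\T$ with $\T=(\mathbb R/4\mathbb Z)^2$. The results hold for all periodic data. By uniqueness, the reflection symmetry, and with it the slip condition, is preserved in time.

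Write $x'=(x_2,x_3)$. The measure $dx'$ is normalized to have mass one, and $\av{\cdot}$ is the mean over $\T$. We fix
\[
\Phi\in C^\infty([0,L]\times\T)\ \text{ with }\ \Phi(0,\cdot)=0,\qquad p_{ex}\in C^\infty(\T).
\]
Let $U=(\rho,\bm u,p)$, and let $\bar U_\pm$ be the constant states of a standing normal shock. Their velocities are $(\bar u_\pm,0,0)$, their Mach numbers satisfy $\bar M_->1>\bar M_+>0$, and their common mass flux is $\bar\rho\bar u$.

\begin{problem}\label{prob}
Find a front $\Sigma(t)=\{x_1=\xi(t,x')\}$ and smooth states $U_\pm$ in $\Omega_-(t)=\{0<x_1<\xi\}$ and $\Omega_+(t)=\{\xi<x_1<L\}$ such that:
\begin{enumerate}
\item $U_\pm$ solve \eqref{euler} and satisfy the Rankine--Hugoniot conditions on $\Sigma(t)$;
\item $U_-=\bar U_-$ at $x_1=0$, and $p_+=\bar p_++\si p_{ex}$ at $x_1=L$;
\item $(U_\pm,\xi)=(U_{\pm,0},\xi_0)$ at $t=0$.
\end{enumerate}
\end{problem}

The initial data are always smooth and compatible: the time derivatives computed from the equations satisfy the boundary and jump conditions to all orders at $t=0$. We regard $U_{-,0}$ as extended to the whole nozzle. Fix an integer $N\ge10$. The distance of the data from the normal shock at $X_0\in(0,L)$ is
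\begin{equation}\label{eps}
\epsilon=\|U_{-,0}-\bar U_-\|_{H^{N+4}}+\|U_{+,0}-\bar U_+\|_{H^N(\Omega_+(0))}+\|\xi_0-X_0\|_{H^{N+1}(\T)} .
\end{equation}
Compatible data with $\epsilon=O(\si)$ arise by starting from the normal shock at $X_0$ and switching on $\si\Phi$ and $\si p_{ex}$ smoothly during a unit of time. Any small smooth perturbation supported away from the shock and the two ends may then be added.

To compare two solutions, we pull each downstream state back to $(0,1)\times\T$ by $x_1=\xi+(L-\xi)y$. We denote by $\dist_k$ the sum of the $H^k$ distances of the pulled back states and of the fronts.

\subsection{Main results and comments}

Up to the area of the cross section, the position function of \cite{WY} is
\[
F(X)=\bar K\av{\Phi}(X)-\frac{\bar\rho_+}{1-\bar M_+^2}\av{\Phi}(L),\qquad \bar K=\bar\rho_++\frac{\ga-1}{\ga+1}\bar\rho_- ,
\]
and the steady positions are the roots of $F(X)=\av{p_{ex}}$. Let $z(\tau)$ solve
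\begin{equation}\label{ode}
\frac{dz}{d\tau}=v(z):=\frac{\ga+1}{4\bar\rho\bar u}\big(F(z)-\av{p_{ex}}\big),\qquad z(0)=X_0 .
\end{equation}
The first theorem makes no assumption on the force or the exit pressure.

\begin{theorem}[Law of motion]\label{thm1}
Let $0<d<L/2$. There are $C_*,c_*>0$ with the following property. Suppose that $\si>0$, that $z(\tau)\in[d,L-d]$ for $0\le\tau\le T$, and that $e^{C_*T}(\epsilon+\sqrt\si)\le c_*$. Then Problem~\ref{prob} has a unique smooth solution for $0\le t\le T/\si$, and
\[
\sum_\pm\|U_\pm(t)-\bar U_\pm\|_{H^N(\Omega_\pm(t))}+\|\xi(t)-z(\si t)\|_{H^N(\T)}\le C_*e^{C_*\si t}(\epsilon+\sqrt\si).
\]
\end{theorem}

Now let $X_*\in(0,L)$ be a zero of $v$. Let $\si\dot p$ be the linear approximation of the downstream pressure perturbation for a steady shock at $X_*$, as in \cite{WY} and Lemma~\ref{lem:qs} below. It solves
\[
(1-\bar M_+^2)\p_1^2\dot p+\Delta'\dot p=-\bar\rho_+\Delta\Phi\quad\text{in }(X_*,L)\times\T .
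\]
It equals $p_{ex}$ at the exit, and at $x_1=X_*$ it is the linearized pressure behind a standing normal shock in the forced supersonic flow. Consider the condition
\begin{equation}\label{nontrap}
(\ga+1)\p_1\dot p+2\bar\rho_+\p_1\Phi>0\qquad\text{in }[X_*,L]\times\T .
\end{equation}
It says that $\p_1(c^2-u_1^2)>0$ to first order in $\si$. The mean of the left side over $\T$ is $-\bar\rho_+\frac{\ga-1+2\bar M_+^2}{1-\bar M_+^2}\av{\Phi}'$. Thus \eqref{nontrap} is a pointwise form of the monotonicity assumption in \cite{WY}, and it implies $F'(X_*)<0$.

\begin{theorem}[Global selection]\label{thm2}
Assume that $v(X_*)=0$ and that \eqref{nontrap} holds. Let $X_0\in(0,L)$ be any point for which $z(\tau)\to X_*$ as $\tau\to\infty$. There are $C_*,c_*>0$ such that, if $\si>0$ and $\epsilon+\si\le c_*$, then Problem~\ref{prob} has a unique smooth solution for all $t\ge0$, and
\begin{equation}\label{glob}
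\sum_\pm\|U_\pm(t)-\bar U_\pm\|_{H^N(\Omega_\pm(t))}+\|\xi(t)-z(\si t)\|_{H^N(\T)}\le C_*(\epsilon+\sqrt\si).
\end{equation}
There is a steady transonic shock solution $(U^s_\pm,\xi^s)$, independent of $X_0$ and of the initial data, such that $U_-=U^s_-$ for $t\ge 2L/(\bar u_--\bar c_-)$ and
\begin{equation}\label{conv}
\dist_{N-1}\big((U_+,\xi)(t),(U_+^s,\xi^s)\big)\le C_*e^{-c_*\si t}.
\end{equation}
It satisfies $\sum_\pm\|U_\pm^s-\bar U_\pm\|_{H^{N-1}}+\|\xi^s-X_*\|_{H^{N-1}}\le C_*\si$.
\end{theorem}

The opposite sign gives instability, with no further condition on the force.

\begin{theorem}[Instability]\label{thm3}
Assume that $v(X_*)=0$ and $F'(X_*)>0$, and let $\Theta>0$. If $\si>0$ is sufficiently small, then every smooth steady solution with
\[
\|U_+^s-\bar U_+\|_{H^N}+\|\xi^s-X_*\|_{H^{N+1}}\le\Theta\si
\]
is nonlinearly unstable. That is, there are $r>0$ and compatible data converging to it in $C^\infty$ such that each of the corresponding solutions reaches $\dist_N\ge r$ from it in finite time.
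\end{theorem}

In all three theorems the front is a Lax shock, with supersonic flow ahead and subsonic flow behind, since the states stay close to $\bar U_\pm$.

The proofs have to overcome three difficulties.

First, the unforced problem has no spectral gap. Sound waves that travel almost parallel to the shock, with transverse wave number $k$, decay only at the rate $|k|^{-2}$ (Remark~\ref{rem:gap}). We call them glancing waves. The boundary condition for the pressure at the shock factors into two first order absorbing conditions. Each factor, applied to the pressure, solves a wave equation that is dissipative both at the shock and at the exit. This gives an energy inequality whose dissipation is one derivative weaker than the energy.

Second, a force of size $\si$ cannot be treated as a perturbation of that inequality. It changes the energy of glancing waves at the rate $\si$, which exceeds $|k|^{-2}$ at high frequency and is also the rate at which the shock moves. We compute this contribution for a general three dimensional steady flow. Modulo time derivatives and dissipated terms, it is a multiple of the left side of \eqref{nontrap}. The multiple depends on the choice of energy. One choice makes it a damping term, which leads to Theorem~\ref{thm2}. Another makes it vanish, which leads to Theorem~\ref{thm3}.

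Third, the shock speed is no larger than the acoustic oscillations behind the shock. A fixed combination of the total mass, momentum and energy in the nozzle filters these out and satisfies \eqref{ode} up to quadratic errors.

Several tools are borrowed. The reduction to a second order boundary condition for the pressure, and the use of dissipative energy integrals for it, go back to Blokhin \cite{BT}. The factored form is that of Higdon's absorbing conditions \cite{Hi}. The trade of regularity for decay follows the two-tier energy method of Guo--Tice \cite{GT}, and the multiplier and cone arguments are of Morawetz and Chetaev type. The function $F$ and the steady linear approximation are those of \cite{WY}. We do not use the existence theorem of \cite{WY}; the steady shock in Theorem~\ref{thm2} is obtained as a limit.

\begin{remark}
For axial data, that is, $\Phi=\Phi(x_1)$ and constant $p_{ex}$, condition \eqref{nontrap} means $\Phi'<0$ on $[X_*,L]$. For fixed $X_*$ its left side is linear in $(\Phi,p_{ex})$. Hence arbitrary transverse components of the same order $\si$ are allowed once the axial component is large enough. If also $\av\Phi'<0$ on $(0,X_*)$, the basin in Theorem~\ref{thm2} is the whole interval $(0,L)$.
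\end{remark}

\begin{remark}
The example of \cite{WY} has $\Phi=\frac L{2\pi}(\cos\frac{2\pi x_1}L-1)$ and steady shocks near $L/4$ and $3L/4$. The second is unstable by Theorem~\ref{thm3}. By Theorem~\ref{thm1}, shocks starting in $(0,3L/4)$ travel toward $L/4$, and those starting in $(3L/4,L)$ travel toward the exit.
\end{remark}

\begin{remark}
Two points are not settled here. If $F'(X_*)<0$ but \eqref{nontrap} fails, as at $L/4$ in this example, glancing waves may be trapped, and we control the solution only for times of order $\si^{-1}|\log(\epsilon+\si)|$. Also, Theorem~\ref{thm3} assumes a smooth steady solution and does not construct one. For axial data it is obtained from ordinary differential equations, while \cite{WY} works in $C^{2,\al}$.
\end{remark}

Section~\ref{sec2} derives the shock speed and a quasi-steady approximation of the flow. Section~\ref{sec3} proves the energy estimates for the linearized subsonic problem. Section~\ref{sec4} turns them into nonlinear estimates, and Section~\ref{sec5} proves the theorems. Throughout, $C$ and $c_0$ denote large and small positive constants. Unless indicated, they depend only on $\bar U_\pm,\ga,L,N,d,\Phi$ and $p_{ex}$.

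\section{The quasi-steady approximation and the shock position}\label{sec2}

\subsection{Linearized Rankine-Hugoniot conditions}

Choose units with $\bar\rho_+=\bar c_+=1$ and set
\[
M=\bar M_+=\bar u_+,\quad \beta^2=1-M^2,\quad m=\bar M_-^{-2},\quad \kappa=\frac2{\ga+1},\quad \Lambda=2\kappa M .
\]
Then $v=(F-\av{p_{ex}})/\Lambda$. The normal shock relations give
\[
\bar u_--M=\frac{\kappa\beta^2}M,\qquad \bar\rho_-=\frac{(\ga+1)M^2}{2+(\ga-1)M^2},\qquad M^2=\frac{\ga-1+2m}{2\ga-(\ga-1)m},
\]
and therefore
\begin{equation}\label{signs}
M^2-m=\frac{(\ga-1)(1-m)^2}{2\ga-(\ga-1)m}>0,\qquad 1+m-2M^2=\frac{(1-m)(2+(\ga-1)m)}{2\ga-(\ga-1)m}>0 .
\end{equation}

From now on $U$ stands for the equivalent variables $(P,\bm u,s)$, where $P=\ga^{-1}\log(p/\bar p_+)$ and $s=P-\log\rho$. Then $c^2=e^{(\ga-1)P+s}$. With $D=\p_t+\bm u\cdot\nabla$, smooth solutions satisfy
\begin{equation}\label{sys}
DP+\dv\bm u=0,\qquad D\bm u+c^2\nabla P=-\si\nabla\Phi,\qquad Ds=0 .
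\end{equation}
We write the left side as $\p_tU+A_i(U)\p_iU$, with summation over repeated indices. It is symmetrized by $\mathsf S=\mathrm{diag}(c^2,1,1,1,1)$, and $A_1$ has the eigenvalues $u_1$ and $u_1\pm c$.

Let $\bm n=(1,-\nabla'\xi)/\sqrt{1+|\nabla'\xi|^2}$, $u_n=\bm u_-\cdot\bm n-\xi_tn_1$ and $j=\kappa(u_n-c_-^2/u_n)$. Near the background, the Rankine--Hugoniot conditions are equivalent to
\[
\bm u_+=\bm u_--j\bm n,\qquad p_+=p_-+\rho_-u_nj,\qquad \rho_+=\frac{\rho_-u_n}{u_n-j}.
\]
We abbreviate this as $U_+=\cH(U_-,\p\xi)$, where $\p\xi=(\xi_t,\nabla'\xi)$. The derivative of $\cH$ in $\p\xi$ at $(\bar U_-,0)$ is the injective map
\begin{equation}\label{R}
\sR\,\p\psi=\Big(-\Lambda\psi_t,\ \kappa(1+m)\psi_t,\ \frac{\kappa\beta^2}M\nabla'\psi,\ r_s\psi_t\Big).
\end{equation}
The value of the constant $r_s$ plays no role.

\subsection{Supersonic flow and local solutions}

Put $T_0=2L/(\bar u_--\bar c_-)$.

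\begin{lemma}\label{lem:up}
Let $\epsilon+\si$ be small. There is a smooth steady supersonic flow $U_-^\si$ in the whole nozzle with inlet value $\bar U_-$, and $U_-^\si=\bar U_-+\si\dot U_-+O(\si^2)$ in every $C^k$. The transverse velocity in $\dot U_-$ has the form $\nabla'\phi_-$. The solution $U_-$ in the whole nozzle with initial value $U_{-,0}$ and inlet value $\bar U_-$ is global. It satisfies $\|U_--\bar U_-\|_{C^{N+2}}\le C(\epsilon+\si)$, and $U_-=U_-^\si$ for $t\ge T_0$.
\end{lemma}

\begin{proof}
Near $\bar U_-$ all eigenvalues of $A_1$ exceed $L/T_0$. The steady system is thus symmetric hyperbolic with $x_1$ as time, and the standard theory \cite{BS} gives $U_-^\si$ and its expansion. The transverse equations $\bar u_-\p_1\dot u_-'=-\nabla'(\bar c_-^2\dot P_-+\Phi)$ give $\phi_-$. In the unsteady problem all characteristics enter at $x_1=0$ and leave at $x_1=L$, so small data give a small smooth solution on $[0,T_0]$. The difference $U_--U_-^\si$ solves a homogeneous linear symmetric system with zero inlet data. By the energy estimate it vanishes for $x_1\le Lt/T_0$.
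\end{proof}

The upstream state in Problem~\ref{prob} is the restriction of this solution, because no characteristic returns from the shock into $\Omega_-$. For the downstream state we use the following known result.

\begin{proposition}[Local theory]\label{prop:loc}
For smooth compatible data with $\epsilon+\si$ small, Problem~\ref{prob} has a unique smooth solution on a maximal interval $[0,T^*)$. If on this interval $\xi$ stays in a compact subinterval of $(0,L)$ and $\|U_+-\bar U_+\|_{H^N}+\|\p\xi\|_{C^2}$ stays below a fixed small constant, then $T^*=\infty$.
\end{proposition}

Near the shock this is the existence and continuation theory for uniformly stable shock fronts, \cite{Ma} and \cite[Section 4]{Me}; shocks in a polytropic gas are uniformly stable. Near the exit it is the theory of noncharacteristic, strictly dissipative boundary problems \cite[Chapter 11]{BS}. Indeed, one characteristic is incoming there, and $\mathsf SA_1$ is positive on vectors with zero pressure component. The two regions are patched by finite speed of propagation.

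\subsection{The determination of the shock speed}

Let
\[
\cU=(\rho,\rho u_1,\rho\mathsf e),\qquad \cF=\big(\rho u_1,\ \rho u_1^2+p,\ (\rho\mathsf e+p)u_1\big),
\]
and let $\bar\cF$ be the common value of $\cF$ at $\bar U_\pm$. At $\bar U_+$ we have
\begin{align*}
d\cF_2&=M\,d\cF_1+M\,du_1+dp,\\
(\ga-1)\,d\cF_3&=\tfrac{\ga-1}2M^2d\cF_1+(1+(\ga-1)M^2)\,du_1+\ga M\,dp .
\end{align*}
Eliminating $du_1$ gives
\begin{equation}\label{l}
\bm l\cdot d\cF=dp,\qquad \bm l=\beta^{-2}\big(-M-\tfrac{\ga-1}2M^3,\ 1+(\ga-1)M^2,\ -(\ga-1)M\big).
\end{equation}
The formula for $\bar\rho_-$ shows that $l_2(1-\bar\rho_-)=\bar K$. Hence
\begin{equation}\label{l2}
l_2+l_3M=\beta^{-2},\qquad l_2\bar\rho_-+l_3M=\beta^{-2}-\bar K .
\end{equation}
Differentiate the planar jump condition $[\cF]=\xi_t[\cU]$ in $\xi_t$, and use \eqref{R}, \eqref{l} and $dp=dP$. This gives $\bm l\cdot(\bar\cU_--\bar\cU_+)=\Lambda$. Define the mean and the corrected shock positions by
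\[
X(t)=\av{\xi(t)},\qquad \cI(t)=\frac1\Lambda\int_{(0,L)\times\T}\bm l\cdot(\cU-\bar\cU_+)\,dx .
\]

\begin{lemma}\label{lem:I}
Every solution of Problem~\ref{prob} satisfies
\begin{equation}\label{I}
\cI=X+\frac1\Lambda\sum_\pm\int_{\Omega_\pm}\bm l\cdot(\cU-\bar\cU_\pm)\,dx,\qquad \ddt\cI=\si v(X)+\frac{I_1+I_2+I_3}\Lambda ,
\end{equation}
where
\begin{gather*}
I_1=\av{p-\bar p_+-\bm l\cdot(\cF-\bar\cF)}\big|_{x_1=L},\qquad I_2=\si\bar K\av{\Phi(\xi,\cdot)-\Phi(X,\cdot)},\\
I_3=-\si\sum_\pm\int_{\Omega_\pm}\big(l_2(\rho-\bar\rho_\pm)\p_1\Phi+l_3(\rho\bm u-M\bm e_1)\cdot\nabla\Phi\big)\,dx .
\end{gather*}
\end{lemma}

\begin{proof}
The first identity follows from $\bm l\cdot(\bar\cU_--\bar\cU_+)=\Lambda$. Since \eqref{euler} holds weakly across the shock,
\[
\Lambda\ddt\cI=-\av{\bm l\cdot(\cF-\bar\cF)}\big|_{x_1=L}-\si\int\rho\,(l_2\p_1\Phi+l_3\bm u\cdot\nabla\Phi)\,dx .
\]
The first term is $I_1-\si\av{p_{ex}}$. By \eqref{l2}, the second is $I_3+\si\bar K\av{\Phi(\xi,\cdot)}-\si\beta^{-2}\av\Phi(L)$.
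\end{proof}

By \eqref{l}, the integrand of $I_1$ is quadratic in $U_+-\bar U_+$.

\subsection{The approximate subsonic flow}

\begin{lemma}\label{lem:qs}
For each $X_1\in(0,L)$ there are smooth functions $\dot U=(\dot P,\dot{\bm u},\dot s)$ and $\phi$ on $[X_1,L]\times\T$, and $\zeta$ on $\T$, such that $\dot u'=\nabla'\phi$ and
\begin{gather}
M\p_1\dot P+\dv\dot{\bm u}=0,\qquad M\p_1\dot{\bm u}+\nabla\dot P=-\nabla\Phi,\qquad\p_1\dot s=0,\label{qs1}\\
\dot P|_{x_1=L}=p_{ex},\qquad \dot U|_{x_1=X_1}=\dot U^*+\sR\big(v(X_1),\nabla'\zeta\big).\label{qs2}
\end{gather}
Here $\dot U^*=\p_{U_-}\cH(\bar U_-,0)\,\dot U_-(X_1,\cdot)$. After rescaling $[X_1,L]$ to a fixed interval, these functions depend smoothly on $X_1$.
\end{lemma}

\begin{proof}
The flux $\cF$ is continuous across a standing normal shock, so $\dot P^*=\bm l\cdot d\cF(\bar U_-)\dot U_-$. Integrating the linearized upstream conservation laws over $(0,X_1)\times\T$ and using \eqref{l2}, we get $\av{\dot P^*}=(\bar K-\beta^{-2})\av\Phi(X_1)$. Consider the Neumann problem
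\[
\beta^2\p_1^2\phi+\Delta'\phi=M\p_1\Phi,\qquad
-M\p_1\phi-\Phi=\begin{cases}\dot P^*-\Lambda v(X_1),&x_1=X_1,\\ p_{ex},&x_1=L.\end{cases}
\]
Its solvability condition is
\[
\Lambda v(X_1)=\av{\dot P^*}-\av{p_{ex}}-\beta^{-2}\big(\av\Phi(L)-\av\Phi(X_1)\big),
\]
which is the definition of $v$. Take the solution with mean zero, and put
\[
\dot P=-\Phi-M\p_1\phi,\qquad\dot{\bm u}=\nabla\phi+a(x')\bm e_1,\qquad\dot s=\dot s(x').
\]
Then \eqref{qs1} and the pressure conditions hold. The functions $a$ and $\dot s$ are fixed by the $u_1$ and $s$ components of \eqref{qs2}. The transverse velocity in $\dot U^*$ is $\nabla'\phi_-$, so the remaining components hold with $\zeta=M\kappa^{-1}\beta^{-2}(\phi-\phi_-)(X_1,\cdot)$.
\end{proof}

For $X_1=X_*$, the function $\dot P$ is the $\dot p$ of \eqref{nontrap}. We write $\tilde U=(\tilde P,\tilde{\bm u},\tilde s)=\si\dot U$ and
\begin{equation}\label{n}
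n=(\ga-1)\p_1\tilde P-2M\p_1\tilde u_1=\si\big((\ga+1)\p_1\dot P+2\p_1\Phi\big).
\end{equation}
Under \eqref{nontrap}, $n\ge c_0\si$ on $[X_1,L]\times\T$ for all $X_1$ close to $X_*$.

\section{The linearized problem in the subsonic region}\label{sec3}

\subsection{The main estimate}

Write $\Omega=\Omega_+(t)$, so that $\p\Omega$ consists of $\Sigma$ and the exit. Multi-indices refer to $(t,x)$, and they are called tangential if they contain no $\p_1$. At a fixed time let
\[
\|W\|_k^2=\sum_{|\al|\le k}\int_\Omega|\p^\al W|^2dx,\qquad |W|_k^2=\sum_{|\al|\le k}\int_{\p\Omega}|\p^\al W|^2dx' .
\]
For a function $\psi(t,x')$, let $|\psi|_k$ be the analogous norm on $\T$. The $C^k$ norms also include time derivatives. The trace theorem gives $|W|_{k-1}\le C\|W\|_k$.

In this section $\xi$ and $U$ are given smooth functions with $d/2\le X_1\le\xi\le L-d/2$. Put $\eta_*=\si^2+\|U-\bar U_+-\tilde U\|_{C^2}$, and assume
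\[
\si+\eta_*+\|\p\xi\|_{C^1}\le C\vr
\]
for some small $\vr=\vr(t)$. We study smooth solutions $W=(w_0,\bm w,w_4)$, $\psi$ of
\begin{equation}\label{lin}
\begin{cases}
\p_tW+A_i(U)\p_iW+\sB W=f&\text{in }\Omega,\\
W=\sR\,\p\psi+h&\text{on }\Sigma,\\
w_0=0&\text{on }x_1=L,
\end{cases}
\end{equation}
where
\[
\sB W=\big(\bm w\cdot\nabla\tilde P,\ \ \bm w\cdot\nabla\tilde{\bm u}+((\ga-1)w_0+w_4)\nabla\tilde P,\ \ \bm w\cdot\nabla\tilde s\big).
\]
Introduce $\bar D=\p_t+M\p_1$ and $Z=\beta^2\p_1-M\p_t$. Then
\begin{equation}\label{Z}
\beta^2\p_1=M\p_t+Z,\qquad\beta^2\bar D=\p_t+MZ,\qquad\beta^2(\bar D^2-\Delta)=\p_t^2-Z^2-\beta^2\Delta' .
\end{equation}
Glancing waves are those on which $Z$ is small. Set $q=\p_tw_0$ and $g=Zw_0$, so that $g_t=Zq$. The energy, the dissipation and the error are
\begin{gather*}
E=\|W\|_2^2,\qquad\cD=\|W\|_1^2+\|ZW\|_1^2+|W|_2^2+|\p\psi|_2^2,\\
\cR=\eta_*E+\|f\|_2\big(\|W\|_2+\|f\|_2\big)+|h|_2^2 .
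\end{gather*}

\begin{proposition}\label{prop:lin}
Let $\fb$ be either $0$ or $2M\beta^{-2}(1+m-2M^2)\,n$. For every sufficiently large $K$ there is $\vr_0>0$ such that, when $\vr\le\vr_0$, there are quadratic functionals $\cE(t)$ and $\cM(t)$ of $W$ satisfying
\begin{gather}
c_0\big(E+K\|q_t\|_0^2\big)\le\cE\le C_KE,\qquad|\cM|\le CE,\notag\\
\ddt\cE+\cD+K\int_\Omega\fb\,q_t^2\,dx\le C\si E+C_K\cR,\label{estI}\\
\ddt\cM+E\le C\big(\|q_t\|_0^2+\cD+\cR\big).\label{estII}
\end{gather}
The constants $c_0$ and $C$ do not depend on $K$.
\end{proposition}

\begin{corollary}\label{cor:lin}
For small $\vr$ the following hold.
\begin{enumerate}
\item[(a)] For each $\theta>0$ there is a functional $\cE\simeq E$ with $\ddt\cE+\frac12\cD\le\theta\si\cE+C\cR$. The constants depend on $\theta$.
\item[(b)] If $n\ge c_0\si$, there is a functional $\cE\simeq E$ with $\ddt\cE+\frac12\cD+\si E\le C\cR$.
\end{enumerate}
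\end{corollary}

\begin{proof}
Let $C$ be the constant in \eqref{estI}, and replace $\cE$ by $\cE+(C+1)\si\cM$. For small $\si$ this gives
\[
\ddt\cE+\tfrac12\cD+\si E+K\int_\Omega\fb\,q_t^2\le C'\si\|q_t\|_0^2+C_K\cR,
\]
with $C'$ independent of $K$. For (a), take $\fb=0$ and $K$ large, and use $\|q_t\|_0^2\le C\cE/K$. For (b), take the other choice of $\fb$, which is at least $c_0\si$ by \eqref{signs}, and take $K$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}\

\medskip\noindent\textit{Step 1. The boundary conditions for the pressure.}
Freezing the coefficients gives
\begin{equation}\label{frozen}
\bar Dw_0+\dv\bm w=\bar f_0,\qquad\bar D\bm w+\nabla w_0=\bar{\bm f},\qquad\bar Dw_4=\bar f_4 ,
\end{equation}
where
\[
\|\bar f\|_1\le\|f\|_1+C(\si+\eta_*)\|W\|_2,\qquad|\bar f|_1\le C\fe,\qquad\fe:=\|f\|_2+|h|_2+\vr|W|_2 .
\]
Subtract $M$ times the equation for $w_0$ from the equation for $w_1$. Also eliminate $\bm w$ from \eqref{frozen}. The results are
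\begin{equation}\label{gq}
g=-\p_tw_1+M\dv'w'+\bar f_1-M\bar f_0,\qquad q_t-Zg-\beta^2\Delta'w_0=O(\p\bar f).
\end{equation}

On a component of $\p\Omega$, write $A\approx B$ if the $L^2(\T)$ norm of $A-B$ is at most $C\fe$. Differentiating the boundary condition along $\Sigma$ gives $\p^\al W\approx\sR\,\p\p^\al\psi$ for tangential $\al$ with $|\al|\le2$. By \eqref{R} and \eqref{gq}, on $\Sigma$ and for tangential $|\al|\le1$,
\begin{equation}\label{psi}
\begin{gathered}
w_0\approx-\Lambda\psi_t,\qquad\Delta'w_0\approx-\Lambda\Delta'\psi_t,\qquad\p^\al q\approx-\Lambda\p^\al\psi_{tt},\\
\p^\al g\approx\kappa\,\p^\al\big(\beta^2\Delta'\psi-(1+m)\psi_{tt}\big).
\end{gathered}
\end{equation}
Eliminating $\psi$ and using \eqref{gq} again, we find
\begin{equation}\label{bc}
2Mg_t\approx(1+m)q_t-\beta^2\Delta'w_0\approx mq_t+Zg\qquad\text{on }\Sigma .
\end{equation}
This is the condition $(Z^2-2MZ\p_t+m\p_t^2)w_0\approx0$. By \eqref{signs}, the polynomial $\la^2-2M\la+m$ has two real roots $0<\la_1<\la_2$. Define
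\[
Q_j=g-\la_jq,\qquad Q=(Q_1,Q_2).
\]
The pairs $Q$ and $(g,q)$ determine each other linearly. At the exit, $q=q_t=\Delta'w_0=0$, so $Zg\approx0$ by \eqref{gq}. Together with \eqref{bc} and $g_t=Zq$, this yields
\begin{equation}\label{robin}
ZQ_j\approx\la_{3-j}\,\p_tQ_j\ \text{ on }\Sigma,\qquad ZQ_j\approx-\la_j\,\p_tQ_j\ \text{ on }x_1=L .
\end{equation}

\medskip\noindent\textit{Step 2. The acoustic energy.}
Let
\[
\Box=D^2+(\dv\bm u)D-\dv(c^2\nabla\,\cdot\,)=\p_\mu\sa^{\mu\nu}\p_\nu,\qquad\mu,\nu\in\{0,1,2,3\}.
\]
For a function $y$ put $\mathcal L=\sa^{\mu\nu}\p_\mu y\,\p_\nu y=(Dy)^2-c^2|\nabla y|^2$. The indices $a,b$ range over $\{2,3\}$. At the background state,
\[
\sa^{1\nu}\p_\nu=-Z,\qquad\sa^{a\nu}\p_\nu=-\p_a,\qquad\beta^2\mathcal L=y_t^2-(Zy)^2-\beta^2|\nabla'y|^2 .
\]
For a vector field $\sX=\sX^\mu\p_\mu$ and a function $\varphi$, set
\begin{align*}
J^\mu&=(\sX y+\varphi y)\,\sa^{\mu\nu}\p_\nu y-\tfrac12\sX^\mu\mathcal L,\\
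\mathcal B&=\sa^{\mu\nu}\p_\nu y\,\big((\p_\mu\sX)y+y\,\p_\mu\varphi\big)+\big(\varphi-\tfrac12\p_\mu\sX^\mu\big)\mathcal L-\tfrac12(\sX\sa^{\mu\nu})\p_\mu y\,\p_\nu y ,
\end{align*}
where $\p_\mu\sX$ is the vector field with differentiated coefficients. The divergence theorem gives
\begin{equation}\label{mult}
\ddt\int_\Omega J^0+\int_{x_1=L}J^1-\int_\Sigma\big(J^1-\xi_tJ^0-\p_a\xi\,J^a\big)=\int_\Omega\big(\mathcal B+(\sX y+\varphi y)\Box y\big).
\end{equation}
For $\sX=\p_t$ and $\varphi=0$, the first integral is
\[
e[y]=\tfrac12\int_\Omega\big(y_t^2+c^2|\nabla y|^2-(\bm u\cdot\nabla y)^2\big)\simeq\|\p y\|_0^2 .
\]
In this case $\mathcal B=O(\eta_*)|\p y|^2$, because $\tilde U$ is independent of time, and $J^1=-y_tZy+O(\vr)|\p y|^2$.

Fix $\omega\ge0$ and define
\[
\cA=e[Q_1]+e[Q_2]+\omega\big(e[g]+m\,e[q]\big)\simeq\|\p Q\|_0^2 .
\]
A term is called negligible if it is bounded by a constant times
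\[
\mathcal N=\si\sqrt{\cD E}+\vr\cD+\cR .
\]
Note that $\fe^2\le C\mathcal N$. By \eqref{robin}, the fluxes of $e[Q_j]$ are dissipative on both components of $\p\Omega$. The flux of $e[g]+m\,e[q]$ is $g_t(Zg+mq_t)$. Up to $O(\fe|Q_t|_0)$, it equals $2Mg_t^2$ on $\Sigma$ and $0$ at the exit. Hence
\begin{equation}\label{A1}
\ddt\cA+\frac{\la_1}2|Q_t|_0^2\le\int_\Omega\Big(\sum_j\Box Q_j\,\p_tQ_j+\omega(\Box g\,g_t+m\,\Box q\,q_t)\Big)+C\mathcal N .
\end{equation}

We next compute $\Box q$ and $\Box g$ to first order in $\si$. Apply $D$ to the equation for $w_0$ in \eqref{lin}, and subtract the divergence of the equation for $\bm w$. Use $\dv D\bm w-D\dv\bm w=\p_iu_j\p_jw_i$, and replace $D\bm w$ by $-\nabla w_0$ in $D(\bm w\cdot\nabla\tilde P)$. This gives
\begin{equation}\label{wave}
\Box w_0=(\dv\tilde{\bm u})\bar Dw_0+2\p_i\tilde u_j\,\p_jw_i+\nabla\tilde P\cdot\nabla(\ga w_0+w_4)+\mathfrak r ,
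\end{equation}
with $\|\mathfrak r\|_1\le C(\si\|W\|_1+\eta_*\|W\|_2+\|f\|_2)$. In particular,
\begin{equation}\label{boxQ}
\|\Box Q\|_0\le C(\si+\eta_*)\sqrt E+C\|f\|_2 .
\end{equation}

Write $A\equiv B$ if $\|A-B\|_0\le C(\si\sqrt\cD+\eta_*\sqrt E+\|f\|_2)$. In a term with a coefficient of size $\si$, we may then drop $W$, $\p W$, $Z\p W$ and $\p\bar f$. By \eqref{Z}, \eqref{frozen} and \eqref{gq}, in such a term we may therefore replace
\begin{gather*}
\p_1\p w_0\to M\beta^{-2}\p q,\qquad\bar D\p w_0\to\beta^{-2}\p q,\qquad\Delta w_0\to\beta^{-4}q_t,\\
\p_t\p_jw_i\to-\beta^2\p_i\p_jw_0,\qquad\p_t\nabla w_4\to0 .
\end{gather*}
Differentiating \eqref{wave} in $t$, and using $\dv\tilde{\bm u}=-M\p_1\tilde P$, we obtain
\begin{align*}
\Box q&\equiv(\dv\tilde{\bm u})\bar Dq+\ga\nabla\tilde P\cdot\nabla q-2\beta^2\p_i\tilde u_j\,\p_i\p_jw_0\\
&\equiv M\beta^{-2}\big((\ga-1)\p_1\tilde P-2M\p_1\tilde u_1\big)q_t+\big(\ga\p_a\tilde P-2M\p_a\tilde u_1-2M\p_1\tilde u_a\big)\p_aq\\
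&\qquad-2\beta^2\p_a\tilde u_b\,\p_a\p_bw_0 .
\end{align*}
Since $Z\Box w_0\equiv0$ and $\p_1\tilde s=0$, only the commutator contributes to $\Box g$:
\begin{align*}
\Box g&\equiv-\beta^2(\p_1\sa^{\mu\nu})\p_\mu\p_\nu w_0\equiv-\beta^2\big(2\p_1\tilde{\bm u}\cdot\nabla\bar Dw_0-(\ga-1)\p_1\tilde P\,\Delta w_0\big)\\
&\equiv\beta^{-2}\big((\ga-1)\p_1\tilde P-2M\p_1\tilde u_1\big)q_t-2\p_1\tilde u_a\,\p_aq .
\end{align*}
Recall that $\tilde u_a=\si\p_a\phi$. Put $\varphi_1=\ga\tilde P-2M(\tilde u_1+\si\p_1\phi)$ and $\varphi_2=-2\si\p_1\phi$. With \eqref{n}, the two results read
\begin{equation}\label{key}
\begin{aligned}
\Box q&\equiv M\beta^{-2}n\,q_t+\nabla'\varphi_1\cdot\nabla'q-2\beta^2\p_a\tilde u_b\,\p_a\p_bw_0,\\
\Box g&\equiv\beta^{-2}n\,q_t+\nabla'\varphi_2\cdot\nabla'q .
\end{aligned}
\end{equation}

By \eqref{boxQ} and $\|g_t\|_0^2\le\cD$, the terms of \eqref{A1} containing $g_t$ are negligible. Since $\la_1+\la_2=2M$ and $\la_1^2+\la_2^2=4M^2-2m$, the rest of the integral is
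\[
\int_\Omega\big((4M^2-2m+\omega m)\Box q-2M\Box g\big)q_t .
\]
By \eqref{key}, the coefficient of $q_t^2$ here is $-\fb$, where
\[
\fb=M\beta^{-2}\big(2(1+m-2M^2)-\omega m\big)n .
\]
The two choices of $\fb$ in the proposition correspond to $\omega=2(1+m-2M^2)/m$, which is positive by \eqref{signs}, and to $\omega=0$.

It remains to treat the integrals
\[
\int_\Omega\nabla'\varphi_j\cdot\nabla'q\;q_t,\qquad\int_\Omega\p_a\tilde u_b\,\p_a\p_bw_0\;q_t .
\]
We claim that each is, up to a negligible term, the time derivative of a functional bounded by $C\si E$. We apply \eqref{mult} to $y=q$ with multipliers of size $\si$. The boundary terms and the term containing $\Box q$ are then negligible. So are the terms of $\mathcal B$ that contain $Zq$, an undifferentiated $q$, a derivative of $\sa$, or the deviation of $\sa$ from its background value.

For $\sX=\varphi_j\p_t$ and $\varphi=0$, what remains of $\mathcal B$ is $-\nabla'\varphi_j\cdot\nabla'q\,q_t$. This proves the claim for the first integral. For $\sX=\tilde u_b\p_b$ and $\varphi=\frac12\p_b\tilde u_b$, what remains is $-\p_a\tilde u_b\,\p_aq\,\p_bq$. Finally,
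\[
\p_a\p_bw_0\,q_t-\p_aq\,\p_bq=\p_t(q\,\p_a\p_bw_0)-\p_a(q\,\p_bq).
\]
Multiplying this by $\p_a\tilde u_b$ and integrating by parts proves the claim for the second integral. Thus there is a functional $\mathcal C$ with $|\mathcal C|\le C\si E$ and
\begin{equation}\label{A2}
\ddt(\cA+\mathcal C)+\frac{\la_1}2|Q_t|_0^2+\int_\Omega\fb\,q_t^2\le C\mathcal N .
\end{equation}

\medskip\noindent\textit{Step 3. The dissipation.}
Put $\mathcal N'=|Q_t|_0^2+\si E+\vr\cD+\cR$. Call a nonnegative quantity $\mathcal Q(t)$ controlled if there is a quadratic functional $\mathcal P$ with
\[
-C\sqrt{\cA E}\le\mathcal P\le CE,\qquad\ddt\mathcal P+\mathcal Q\le C\mathcal N' .
\]
Sums of controlled quantities are controlled. So is any quantity that satisfies such an inequality with an additional controlled term on the right. We show that $\cD$ is controlled.

Let $\chi=x_1-L+d/4$. Then $\chi=d/4$ at the exit and $\chi\le-d/4$ on $\Sigma$. Apply \eqref{mult} to $y=Q_j$ with $\sX=\chi Z$ and $\varphi=\beta^2/2$. For the background coefficients,
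\[
\mathcal B=-(Zy)^2,\qquad J^1=\tfrac12\chi\big(\beta^2|\nabla'y|^2-y_t^2-(Zy)^2\big)-\tfrac12\beta^2y\,Zy .
\]
The corrections due to the actual coefficients and to $\p\xi$ are $O(\mathcal N')$. By \eqref{robin} and \eqref{boxQ}, there is a functional with $|\mathcal P_1|\le C\sqrt{\cA E}$ and
\begin{equation}\label{mor}
\ddt\mathcal P_1+c_0\big(\|ZQ\|_0^2+|\p Q|_0^2\big)\le C\mathcal N'+C|Q|_0\big(|Q_t|_0+\fe\big).
\end{equation}

Next, $-2x_1qZq=M\p_t(x_1q^2)-\beta^2\p_1(x_1q^2)+\beta^2q^2$, and $q=0$ at the exit. Integration gives
\begin{equation}\label{qq}
\ddt\int_\Omega Mx_1q^2+c_0\big(\|q\|_0^2+|q|_0^2\big)\le C\|ZQ\|_0^2 .
\end{equation}
By \eqref{psi}, the means over $\Sigma$ satisfy $2M\av g\approx(1+m)\av q$. The Poincar\'e inequality on $\T$ therefore bounds $g$ in $L^2(\Sigma)$ by $C(|q|_0+|\p Q|_0+\fe)$. Since $\beta^2\p_1g=Zg+MZq$, integration in $x_1$ gives
\begin{equation}\label{gg}
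\|g\|_0+|g|_0\le C\big(|q|_0+|\p Q|_0+\|ZQ\|_0+\fe\big).
\end{equation}
Add a small multiple of \eqref{qq} to \eqref{mor} and use \eqref{gg}. The last term of \eqref{mor} is then absorbed by Young's inequality. Hence $\|Q\|_0^2+\|ZQ\|_0^2+|Q|_1^2$ is controlled.

Since $\beta^2\p_1w_0=g+Mq$ and $w_0=0$ at the exit, $\|w_0\|_0+|w_0|_0\le C\|Q\|_0$. By \eqref{psi}, the quantities
\[
|\psi_t|_0^2,\qquad|\psi_{tt}|_1^2,\qquad|\Delta'\psi|_1^2
\]
are controlled. By elliptic estimates on $\T$, so is $|\p\psi|_2^2$. The boundary condition now controls the tangential derivatives of $W$ on $\Sigma$ up to order two. The other derivatives on $\Sigma$ follow from \eqref{frozen}, because $A_1(\bar U_+)$ is invertible. At the exit, each derivative of $w_0$ of order at most two either vanishes or is a combination of $Q$ and $\p Q$. So these traces are controlled too.

We finish with the symmetric energy of the Euler system. Let $\Gamma$ be a scalar differential operator with constant coefficients and order at most two. Then
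\[
\|(\p_t+A_i(U)\p_i)\Gamma W\|_0\le C(\si+\eta_*)\sqrt E+C\|f\|_2,
\]
and
\[
\mathsf SA_1W\cdot W=u_1\mathsf SW\cdot W+2c^2w_0w_1\ge\tfrac M2|W|^2-Cw_0^2 .
\]
Differentiate $\int_\Omega\mathsf S\,\p^\al W\cdot\p^\al W$ in time and sum over $|\al|\le2$. The boundary terms on $\Sigma$, and those involving $w_0$ alone at the exit, are already controlled. It follows that $|W|_2^2$ is controlled, by a functional that is bounded below by $c_0E-C\sqrt{\cA E}$. With the weight $2L-x_1$, the same computation gives
\begin{equation}\label{std}
\ddt\int_\Omega(2L-x_1)\,\mathsf S\,\Gamma W\cdot\Gamma W+c_0\|\Gamma W\|_0^2\le C\big(\|\Gamma w_0\|_0^2+|W|_2^2+\si E+\cR\big).
\end{equation}
Thus $\|\Gamma W\|_0^2$ is controlled whenever $\|\Gamma w_0\|_0^2$ is. This applies to $\Gamma=1,\p_t,Z,Z\p_t,Z^2$. The equation $\p_aw_0=-\bar Dw_a+\bar f_a$ and \eqref{Z} then show that it applies to $\Gamma=\p_a$ and $\Gamma=Z\p_a$. We have proved that there is $\mathcal P$ with
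\begin{equation}\label{P}
c_0E-C\sqrt{\cA E}\le\mathcal P\le CE,\qquad\ddt\mathcal P+2\cD\le C\mathcal N' .
\end{equation}

\medskip\noindent\textit{Step 4. Conclusion.}
Let $\cE=K(\cA+\mathcal C)+\mathcal P$. For large $K$ and small $K\si$, we have $\cE\ge c_0(E+K\cA)$, which gives the stated bounds. Add $K$ times \eqref{A2} to \eqref{P}. The term $C|Q_t|_0^2$ is absorbed for large $K$, and $CK\vr\cD\le\frac12\cD$ for small $\vr$. Also
\[
CK\si\sqrt{\cD E}\le\tfrac12\cD+CK^2\si^2E\le\tfrac12\cD+CK^2\cR .
\]
This proves \eqref{estI}.

For \eqref{estII}, use \eqref{std} successively with $\Gamma=\p_t^2$, $\p_t\p_a$ and $\p_a\p_b$. In the first case $\Gamma w_0=q_t$. In each later case, $\p_aw_0=-\bar Dw_a+\bar f_a$ expresses $\Gamma w_0$ through the derivatives estimated just before, $Z\p W$ and $\p\bar f$. These derivatives together with $\|W\|_1^2+\|ZW\|_1^2$ bound $E$. A linear combination of the three estimates gives \eqref{estII}, after $C\si E$ is absorbed on the left. \qed

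\begin{remark}\label{rem:gap}
Let $\si=0$, $U=\bar U_+$, $\xi\equiv X$ and $\ell=(L-X)/\beta^2$. The function
\[
w_0=e^{i\varpi(t+Mx_1/\beta^2)+ik\cdot x'}\sin\big(\vartheta(L-x_1)/\beta^2\big)
\]
satisfies the wave equation, the exit condition and \eqref{bc} exactly when $\varpi^2=\vartheta^2+\beta^2|k|^2$ and $\tan(\vartheta\ell)=2iM\varpi\vartheta/(\vartheta^2+m\varpi^2)$. For large $|k|$ the implicit function theorem gives a root $\vartheta$ near $\pi/\ell$, with $\operatorname{Im}\varpi\sim2\pi^2M/(m\ell^3\beta^2|k|^2)$. This explains the loss of one derivative between $E$ and the interior part of $\cD$.
\end{remark}

\section{The nonlinear estimates}\label{sec4}

\subsection{The setting}

Given $X_1$, define
\[
U^r=\bar U_++\tilde U+\big(\ga^{-1}\log(1+\ga\si p_{ex})-\si p_{ex},\,0,\,0\big),\qquad V=U_+-U^r,\qquad\hat\xi=\xi-\si\zeta .
\]
The pressure component $V_0$ vanishes at the exit. We use two settings, each with a quantity $\fs$ that measures the error in the jump conditions.
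\begin{enumerate}
\item[(G)] $X_1=d/2$, the front stays in $[d/2,L-d/2]$, and $\fs=\si+\epsilon\mathbf 1_{[0,T_0]}(t)$.
\item[(L)] $v(X_*)=0$ with $X_*\in[d,L-d]$, and $\si^{1/3}\le\de\le d/2$. The upstream flow is $U_-^\si$, the front satisfies $|\xi-X_*|\le\de$, $X_1=X_*-\de$, and $\fs=\de\si$.
\end{enumerate}
Constants do not depend on $\de$. Put
\[
\eta=\|V\|_{C^{N-5}}+\|\p\hat\xi\|_{C^{N-5}},\qquad\vr=\si+\eta+\fs .
\]
Then $\eta_*\le C(\si^2+\eta)$ for the coefficient $U=U_+$. Lemma~\ref{lem:I} gives
\begin{equation}\label{Iode}
|\cI-X|\le C\vr,\qquad\Big|\ddt\cI-\si v(\cI)\Big|\le C\vr^2 .
\end{equation}

By \eqref{qs1}, $V$ satisfies
\begin{equation}\label{Veq}
\p_tV+A_i(U_+)\p_iV+\big(A_i(U_+)-A_i(U^r)\big)\p_iU^r=r(x),\qquad\|r\|_{C^{N+1}}\le C\si^2 .
\end{equation}
The third term equals $\sB V$ plus $V$ times a smooth matrix function of $(x,V)$ of size $O(\si^2+\si|V|)$. On $\Sigma$,
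\begin{equation}\label{Vbc}
V=\sR\,\p\hat\xi+\mathfrak m+\sR_1\p\hat\xi,\qquad\mathfrak m(t,x)=\cH\big(U_-,(0,\si\nabla'\zeta)\big)-U^r .
\end{equation}
Here $\sR_1$ is a smooth function of $(U_--\bar U_-,\p\hat\xi,\si\nabla'\zeta)$ that vanishes at zero.

In (G), all derivatives of $\mathfrak m$ up to order $N+1$ are $O(\fs)$. In (L) they are $O(\si)$. Moreover, \eqref{qs2} gives $\mathfrak m=-\si\sR(v(X_1),0)+O(\si^2)$ at $x_1=X_1$, with $v(X_1)=O(\de)$. So in both settings the tangential derivatives of $\mathfrak m$ up to order $N$ are $O(\fs)$ on $\Sigma$.

\subsection{The energy inequalities}

\begin{lemma}\label{lem:en}
Suppose that $\vr\le\vr_0$ with $\vr_0$ small. There are functionals $\cE_k\simeq\|V\|_k^2+\si^4$, $1\le k\le N$, and a real constant $\nu_0$ such that
\begin{equation}\label{en}
\ddt\cE_k+c_0\cE_{k-1}\le(C\eta-\nu_0\si)\cE_k+C\fs^2,\qquad2\le k\le N .
\end{equation}
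In setting \textup{(L)}, if \eqref{nontrap} holds and $\de$ is small, one can take $\nu_0>0$. In both settings,
\begin{equation}\label{front}
|\p\hat\xi|_{k-1}\le C(\|V\|_k+\fs),\qquad\eta\le C(\|V\|_{N-3}+\fs).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{Veq} and \eqref{Vbc} produces products of derivatives of $V$ and $\p\hat\xi$ of total order at most $N+1$. Since $N\ge10$, at most one factor has order greater than $N-5$. All other factors are bounded by $\eta$.

Solve \eqref{Veq} for $\p_1V$ and argue by induction on the number of $x_1$ derivatives. This gives, pointwise in $\overline\Omega$ and for $k\le N$,
\begin{equation}\label{normal}
\sum_{|\al|\le k}|\p^\al V|\le C\sum_{|\al|\le k,\ \al\text{ tangential}}|\p^\al V|+C\si^2 .
\end{equation}
For tangential $\al$, put $h_\al=(\p^\al V)|_\Sigma-\sR\,\p\p^\al\hat\xi$. Differentiate \eqref{Vbc} along $\Sigma$. Each resulting term of $h_\al$, or of its derivatives, is either $O(\fs)$ or a product of an $O(\vr)$ factor and a derivative of $V$ or $\p\hat\xi$. Thus
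\begin{equation}\label{hal}
|h_\al|_j\le C\fs+C\vr\big(|V|_{|\al|+j}+|\p\hat\xi|_{|\al|+j}\big),\qquad|\al|+j\le N .
\end{equation}
The same bound holds in the supremum norm when $|\al|+j\le N-5$. Since $\sR$ is injective, the trace and Sobolev inequalities give \eqref{front}.

Fix $2\le k\le N$. For tangential $\al$ with $|\al|\le k-2$, the pair $W=\p^\al V$, $\psi=\p^\al\hat\xi$ solves \eqref{lin} with $h=h_\al$ and
\begin{equation}\label{fal}
\|f\|_2\le C(\si+\eta)\|V\|_k+C\si^2 .
\end{equation}
If $\p^\al=\p_t^j$, then $\si+\eta$ can be replaced by $\si^2+\eta$ in \eqref{fal}, because $\p_t$ commutes with $\sB$ and $\p_tU_+=\p_tV$. Let $\cD_k$ be the sum of the dissipations $\cD$ over these $\al$. By \eqref{normal},
\[
\sum_\al\|\p^\al V\|_2^2+\si^4\simeq\|V\|_k^2+\si^4,\qquad\|V\|_{k-1}^2+|V|_k^2+|\p\hat\xi|_k^2\le C(\cD_k+\si^4).
\]
Since $\si^2\|V\|_k\le\si\|V\|_k^2+\si^3$ and $\si^3\le\fs^2$, estimates \eqref{hal} and \eqref{fal} give
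\begin{equation}\label{Ral}
\cR[\p^\al V]\le C(\si+\eta)\|V\|_k^2+C\vr^2\cD_k+C\fs^2 .
\end{equation}
Let $\cE^{\rm all}$ be the sum over $\al$ of the functionals of Corollary~\ref{cor:lin}(a) with $\theta=1$. Then
\begin{equation}\label{all}
\ddt\cE^{\rm all}+\tfrac14\cD_k\le C(\si+\eta)\|V\|_k^2+C\fs^2 .
\end{equation}
This proves \eqref{en} with $\cE_k=\cE^{\rm all}+\si^4$, $\cE_1=\|V\|_1^2+\si^4$ and some $\nu_0<0$.

Now assume (L) and \eqref{nontrap}, so that $n\ge c_0\si$. Let $E^{\rm t}=\sum_{j\le k-2}\|\p_t^jV\|_2^2$, and let $\cE^{\rm t}\simeq E^{\rm t}$ be the sum of the functionals of Corollary~\ref{cor:lin}(b) for these time derivatives. Use the improved form of \eqref{fal}, together with
\[
\si^2\|V\|_k\le\de\si\|V\|_k^2+\si^3/\de\le\de\si\|V\|_k^2+\fs^2 .
\]
The result is
\begin{equation}\label{top}
\ddt\cE^{\rm t}+\si E^{\rm t}\le C(\de\si+\eta)\|V\|_k^2+C\vr^2\cD_k+C\fs^2 .
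\end{equation}

It remains to recover the transverse derivatives. We claim that, for every tangential $\al$ with $|\al|\le k$,
\begin{equation}\label{ell}
\|\p^\al V_0\|_0^2\le C\big(E^{\rm t}+\cD_k+\vr^2\|V\|_k^2+\si^4\big).
\end{equation}
This is clear if $\al$ contains at most two $x'$ derivatives. Otherwise write $\p^\al V_0=\p_a\p_bw_0$ with $W=\p^{\al'}V$. Flatten $\Sigma$ and apply the elliptic estimate on each torus. This gives
\[
\|\p_a\p_bw_0\|_0\le C\|\Delta'w_0\|_0+C\vr\|W\|_2 .
\]
By \eqref{gq}, $\beta^2\Delta'w_0=\p_t^2w_0-Z^2w_0+O(\p\bar f)$. The first term has two fewer $x'$ derivatives, and the second is bounded by $\sqrt{\cD_k}$. The claim follows by induction.

Sum \eqref{estII} over $\al$ and use \eqref{Ral} and \eqref{ell}. After absorbing $C\vr\|V\|_k^2$, we obtain a functional with $|\cM_k|\le C\|V\|_k^2$ and
\begin{equation}\label{Mk}
\ddt\cM_k+\|V\|_k^2\le C\big(E^{\rm t}+\cD_k+\fs^2\big).
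\end{equation}
Define $\cE_k=\cE^{\rm all}+K_1\si\cM_k+K_2\cE^{\rm t}+\si^4$. Choose $K_1$ to exceed the constant in \eqref{all} by $2$. Then choose $K_2$ so that $K_2\si E^{\rm t}$ absorbs the term $CK_1\si E^{\rm t}$ coming from \eqref{Mk}. Finally take $\de$ and $\vr_0$ small. Adding \eqref{all}, \eqref{top} and \eqref{Mk} with these weights gives
\[
\ddt\cE_k+\tfrac18\cD_k+\si\|V\|_k^2\le C\eta\|V\|_k^2+C\fs^2 .
\]
This is \eqref{en} with $\nu_0>0$.
\end{proof}

The next lemma closes these estimates on a time interval of length comparable to $1/\si$.

\begin{lemma}\label{lem:boot}
There is $c_1>0$ with the following property. Let $0<t_1-t_0\le1/\si$, and suppose that $\vr(t_0)\le\vr_0/2$, $\cE_N(t_0)\le\epsilon_0^2$ and $\fs\le\fs_0+\epsilon_0\mathbf 1_{[t_0,t_0+T_0]}$, where
\[
\epsilon_0+\si+\fs_0(1+t_1-t_0)\le c_1 .
\]
Then, as long as the front stays in the range required by the setting, the solution continues on $[t_0,t_1]$ with $\vr\le\vr_0/2$. With $\lambda=1+t-t_0$, it satisfies
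\begin{equation}\label{boot}
\cE_N(t)+\int_{t_0}^t(\cE_{N-1}+\eta^2)\le C(\epsilon_0^2+\fs_0^2\lambda),\qquad\int_{t_0}^t\eta\le C(\epsilon_0+\fs_0\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Work on the largest interval on which the solution exists, $\vr\le\vr_0$ and $\int_{t_0}^t\eta\le1$. There the integrating factor of the term $(C\eta-\nu_0\si)\cE_k$ in \eqref{en} is bounded above and below. Multiply \eqref{en} with $k=N-j$ by this factor and by $\lambda^j$. Differentiating the weight produces $j\lambda^{j-1}\cE_{N-j}$, whose integral is bounded by the previous step. By induction, for $j=0,1,2$,
\[
\lambda^j\cE_{N-j}(t)+\int_{t_0}^t\lambda^j\cE_{N-j-1}\le C(\epsilon_0^2+\fs_0^2\lambda^{j+1}).
\]
The case $j=0$ and \eqref{front} give the first bound in \eqref{boot}. By the case $j=2$ and the Cauchy--Schwarz inequality, the integral of $\sqrt{\cE_{N-3}}$ over $2^i\le\lambda\le2^{i+1}$ is at most $C(2^{-i/2}\epsilon_0+2^i\fs_0)$. Summing over $i$ and using \eqref{front} gives the second bound. For small $c_1$, these bounds imply $\vr\le\vr_0/2$ and $\int\eta\le\frac12$. Continuity and Proposition~\ref{prop:loc} finish the proof.
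\end{proof}

\subsection{The difference of two solutions}

Consider two solutions $(V^1,\xi^1)$ and $(V^2,\xi^2)$ in setting (L). Let $\eta$ and $\vr$ now be the sums of their values for the two solutions, and assume that $\vr$ is small. On the subsonic region of the first solution, define
\begin{gather*}
\psi=\xi^1-\xi^2,\qquad\tilde V(t,x)=V^2\Big(t,\,x_1-\psi\,\frac{L-x_1}{L-\xi^1},\,x'\Big),\\
W=V^1-\tilde V,\qquad Y=\cI^1-\cI^2 .
\end{gather*}

\begin{lemma}\label{lem:diff}
The pair $(W,\psi)$ solves \eqref{lin} with $U=U_+^1$ and $\xi=\xi^1$, and
\begin{gather}
|\psi|_1\le C(|Y|+\|W\|_1),\qquad\cR\le C(\si^2+\eta)(E+Y^2)+C\vr\cD,\label{d1}\\
\Big|\ddt Y-\si v'(X_*)Y\Big|\le C(\de\si+\vr^2)|Y|+C\vr\sqrt\cD .\label{d2}
\end{gather}
\end{lemma}

\begin{proof}
The change of variables maps the first subsonic region onto the second and fixes the exit. The chain rule produces terms that are $(\psi,\p\psi)$ times derivatives of $V^2$. Shifting the argument of $U^r$ and $r$ produces terms that are $\psi$ times $O(\si\eta+\si^2)$. So $\tilde V$ satisfies \eqref{Veq} up to an error whose $\|\cdot\|_2$ norm is at most $C(\si^2+\eta)|\psi|_3$. Subtracting the two equations and the two conditions \eqref{Vbc}, we obtain \eqref{lin} with
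\[
\|f\|_2\le C(\si^2+\eta)(\|W\|_2+|\psi|_3),\qquad|h|_j\le C\si|\psi|_0+C\vr|\p\psi|_j\quad(j\le2).
\]
The boundary condition gives $|\p\psi|_0\le C\|W\|_1+C\si|\psi|_0$. The first identity in \eqref{I} gives
\begin{equation}\label{Ypsi}
|Y-\av\psi|\le C\|W\|_0+C\vr|\psi|_0 .
\end{equation}
With the Poincar\'e inequality on $\T$, these imply the first bound in \eqref{d1}. Hence $|\psi|_3\le C(|Y|+\sqrt\cD)$, and the second bound follows.

For the remainders in Lemma~\ref{lem:I}, we have
\begin{gather*}
|I_1^1-I_1^2|\le C\vr|W|_0,\qquad|I_2^1-I_2^2|\le C\si\big(|\nabla'\psi|_0+\vr|\psi|_0\big),\\
|I_3^1-I_3^2|\le C\si\big(\|W\|_0+\vr|\psi|_0\big).
\end{gather*}
Also $v(X^1)-v(X^2)=(v'(X_*)+O(\de))\av\psi$. Together with \eqref{Ypsi}, this proves \eqref{d2}.
\end{proof}

\section{Completion of the proofs}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We use setting (G). At $t=0$, the equations and the jump conditions express all time derivatives through the data. Hence $\sqrt{\cE_N(0)}+\vr(0)\le C(\epsilon+\si)$.

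Apply Lemma~\ref{lem:boot} with $\fs_0=\si$ on consecutive intervals of length $c_2/\si$, where $c_2=\min\{1,c_1/4\}$. On each interval, the quantity $\cE_N+\epsilon^2+\si$ grows at most by a fixed factor. Therefore
\begin{equation}\label{growth}
\cE_N(t)+\vr(t)^2+\int_0^t\vr^2\le Ce^{C\si t}(\epsilon^2+\si),
\end{equation}
as long as the right side is small and the front stays in $[d/2,L-d/2]$. By \eqref{Iode}, \eqref{growth} and Gronwall's inequality,
\[
|\cI(t)-z(\si t)|\le e^{C\si t}\Big(|\cI(0)-X_0|+C\int_0^t\vr^2\Big)\le Ce^{C\si t}(\epsilon+\sqrt\si).
\]
Now \eqref{Iode} and \eqref{front} give the same bound for $\|\xi(t)-z(\si t)\|_{H^N}$. If $C_*$ is large and $c_*$ is small, the front stays within $d/4$ of $z(\si t)\in[d,L-d]$, and the right side of \eqref{growth} remains small. So the argument continues up to $t=T/\si$. The upstream estimate is in Lemma~\ref{lem:up}.
\end{proof}

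\begin{proof}[Proof of Theorem~\ref{thm2}]
Choose $d$ with $X_0,X_*\in[d,L-d]$. Since $z$ is monotone, it stays in this interval. We fix a small $\de$, then a large $T$, and finally take $\epsilon+\si$ small. Constants $C_T$ may depend on $T$.

\medskip\noindent\textit{Step 1. Global existence.}
Choose $T$ so that $|z(\tau)-X_*|\le\de/8$ for $\tau\ge T$, and put $t_j=(T+j)/\si$. For small $\si$ we have $t_0\ge T_0$. By Theorem~\ref{thm1} and its proof, the solution is in setting (L) at time $t_0$, and
\[
\sqrt{\cE_N(t_0)}+|\cI(t_0)-z(T)|\le C_T(\epsilon+\sqrt\si).
\]
Here we used that the reference flows of (G) and (L) differ by $O(\si)$.

Let $\epsilon_j^2=\cE_N(t_j)$. As long as $|\xi-X_*|\le\de$, Lemma~\ref{lem:boot} with $\fs_0=\de\si$ gives
\begin{equation}\label{etaj}
\int_{t_j}^{t_{j+1}}\eta\le C(\epsilon_j+\de).
\end{equation}
By \eqref{en} with $k=N$ and $\nu_0>0$,
\[
\epsilon_{j+1}^2\le e^{-\nu_0+C(\epsilon_j+\de)}\epsilon_j^2+C\si\le e^{-\nu_0/2}\epsilon_j^2+C\si .
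\]
By induction, $\epsilon_j^2\le e^{-j\nu_0/2}\epsilon_0^2+C\si$, so Lemma~\ref{lem:boot} applies on every interval. It yields
\begin{equation}\label{unif}
\sup_{[t_j,t_{j+1}]}(\cE_N+\vr^2)+\int_{t_j}^{t_{j+1}}\vr^2\le C_T(\epsilon^2+\si).
\end{equation}
Since $v'\le-c_0$ near $X_*$, \eqref{Iode} gives
\[
\ddt|\cI-z(\si t)|\le-c_0\si|\cI-z(\si t)|+C\vr^2 .
\]
With \eqref{unif}, this shows that $|\cI-z(\si t)|\le C_T(\epsilon+\sqrt\si)$ for $t\ge t_0$. Hence $|\xi-X_*|\le\de/2$, and the solution never leaves setting (L). It is therefore global and satisfies \eqref{glob}.

\medskip\noindent\textit{Step 2. Contraction.}
Take any two solutions that satisfy the bounds of Step 1 for $t\ge t_0$. Apply Corollary~\ref{cor:lin}(b) to their difference. By \eqref{d1}, \eqref{d2} and Young's inequality,
\begin{align*}
\ddt\cE+\tfrac14\cD+\si E&\le C(\si^2+\eta)(E+Y^2),\\
\ddt Y^2&\le\big(2v'(X_*)+C\de\big)\si Y^2+\tfrac14\cD+C\vr^2Y^2 .
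\end{align*}
Since $v'(X_*)<0$ and $\vr^2\le C(\si^2+\eta)$, it follows that
\[
\ddt(\cE+Y^2)\le(-2c_0\si+C\eta)(\cE+Y^2).
\]
By \eqref{etaj}, the integral of $C\eta$ over any interval of length $1/\si$ is less than $c_0$. Thus $\cE+Y^2\le Ce^{-c_0\si(t-t_0)}$. By \eqref{d1}, the two solutions approach each other exponentially in $\dist_0$. Interpolation with the uniform $H^N$ bounds gives the same in $\dist_{N-1}$, with a smaller rate that is still proportional to $\si$.

\medskip\noindent\textit{Step 3. The limit.}
Apply Step 2 to a solution and its translate by an arbitrary positive time. The estimate is uniform in the translation. So the solution converges in $\dist_{N-1}$ at the rate \eqref{conv}, and the limit is a steady solution of Problem~\ref{prob} with $U_-^s=U_-^\si$. Step 2 also shows that any two solutions have the same limit.

For large $j$ we have $\epsilon_j^2\le C\si$. By \eqref{boot}, the mean of $\cE_{N-1}$ over $[t_j,t_{j+1}]$ is then at most $C\si^2$. Hence the limit satisfies $\|V^s\|_{N-1}\le C\si$, and \eqref{front} gives $\vr+\|\nabla'\xi^s\|_{H^{N-2}}\le C\si$. Its corrected position $\cI$ is constant, so \eqref{Iode} gives $|v(\cI)|\le C\si$. Therefore $|\av{\xi^s}-X_*|\le C\si$.
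\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Choose $d$ with $X_*\in[d,L-d]$, and put $\theta=v'(X_*)>0$. Let $\cE$ be the functional of Corollary~\ref{cor:lin}(a) with parameter $\theta/2$. We use setting (L), with $\de$ small and $\si$ small depending on $\de$ and $\Theta$.

For the steady solution, $\sqrt{\cE_N}+\eta\le C_\Theta\si$. Then \eqref{en} gives
\[
c_0\cE_{N-1}\le C_\Theta\si^3+C\de^2\si^2\le C'\de^2\si^2 .
\]
By \eqref{front}, its value of $\eta$ is at most $C\de\si$, with $C$ independent of $\Theta$.

Choose $W_0=W_0(x_1)\in C_c^\infty((X_*+d/2,L))$, with zero transverse velocity, such that
\[
\int\bm l\cdot d\cU(\bar U_+)W_0\,dx\ne0 .
\]
This is possible because $\bm l\ne0$ and $d\cU$ is invertible in the variables $(P,u_1,s)$. For small $\varepsilon>0$, add $\varepsilon W_0$ to $U_+^s$ and leave $U_-^s$ and $\xi^s$ unchanged. These data are compatible. For the difference between the perturbed and the steady solution, $\cE(0)\le C\varepsilon^2$ and $|Y(0)|\ge c_0\varepsilon$. So there is $K_1\ge1$, independent of $\de$, $\si$ and $\varepsilon$, with $K_1Y(0)^2>\cE(0)$.

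Set $r=\de\si$, and suppose that the perturbed solution stays at $\dist_N<r$ from the steady one throughout its lifespan. By \eqref{Veq}, \eqref{front} and continuity, it remains in setting (L) with $\eta\le C\de\si$ and $\vr\le C\si$. It is then global by Proposition~\ref{prop:loc}. Corollary~\ref{cor:lin}(a) and Lemma~\ref{lem:diff} give
\begin{align*}
\ddt\cE+\tfrac14\cD&\le\tfrac\theta2\si\cE+C\de\si(\cE+Y^2),\\
\ddt(K_1Y^2)&\ge(2\theta-C\de)\si K_1Y^2-\tfrac14\cD-CK_1^2\si^2Y^2 .
\end{align*}
For small $\de$ and $\si$, subtraction yields
\[
\ddt(K_1Y^2-\cE)\ge\theta\si\,(K_1Y^2-\cE).
\]
Thus $Y$ grows exponentially. This is impossible, since both corrected positions are bounded by \eqref{Iode}. Hence the perturbed solution reaches $\dist_N\ge r$ in finite time for every small $\varepsilon>0$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BS} S. Benzoni-Gavage and D. Serre, \emph{Multidimensional Hyperbolic Partial Differential Equations}, Oxford University Press, 2007.

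\bibitem{BT} A. Blokhin and Y. Trakhinin, Stability of strong discontinuities in fluids and MHD, in \emph{Handbook of Mathematical Fluid Dynamics I}, North-Holland, 2002, 545--652.

\bibitem{ChF} G.-Q. Chen and M. Feldman, Multidimensional transonic shocks and free boundary problems for nonlinear equations of mixed type, \emph{J. Amer. Math. Soc.} 16 (2003), 461--494.

\bibitem{CY} S. Chen and H. Yuan, Transonic shocks in compressible flow passing a duct for three-dimensional Euler systems, \emph{Arch. Ration. Mech. Anal.} 187 (2008), 523--556.

\bibitem{CF} R. Courant and K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, 1948.

\bibitem{CR} F. E. C. Culick and T. Rogers, The response of normal shocks in diffusers, \emph{AIAA J.} 21 (1983), 1382--1390.

\bibitem{EGM} P. Embid, J. Goodman and A. Majda, Multiple steady states for 1-D transonic flow, \emph{SIAM J. Sci. Statist. Comput.} 5 (1984), 21--41.

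\bibitem{FHXX} B. Fang, F. Huang, W. Xiang and F. Xiao, Persistence of the steady planar normal shock structure in 3-D unsteady potential flows, arXiv:2108.09207.

\bibitem{FX} B. Fang and Z. Xin, On admissible locations of transonic shock fronts for steady Euler flows in an almost flat finite nozzle with prescribed receiver pressure, \emph{Comm. Pure Appl. Math.} 74 (2021), 1493--1544.

\bibitem{GR} D. Ginsberg and I. Rodnianski, The stability of irrotational shocks and the Landau law of decay, arXiv:2403.13568.

\bibitem{GT} Y. Guo and I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, \emph{Arch. Ration. Mech. Anal.} 207 (2013), 459--531.

\bibitem{Hi} R. L. Higdon, Absorbing boundary conditions for difference approximations to the multi-dimensional wave equation, \emph{Math. Comp.} 47 (1986), 437--459.

\bibitem{Ka} A. Kantrowitz, The formation and stability of normal shock waves in channel flows, NACA Technical Note 1225, 1947.

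\bibitem{LXY} J. Li, Z. Xin and H. Yin, Transonic shocks for the full compressible Euler system in a general two-dimensional de Laval nozzle, \emph{Arch. Ration. Mech. Anal.} 207 (2013), 533--581.

\bibitem{Liu} T.-P. Liu, Nonlinear stability and instability of transonic flows through a nozzle, \emph{Comm. Math. Phys.} 83 (1982), 243--260.

\bibitem{LRXX} T. Luo, J. Rauch, C. Xie and Z. Xin, Stability of transonic shock solutions for one-dimensional Euler--Poisson equations, \emph{Arch. Ration. Mech. Anal.} 202 (2011), 787--827.

\bibitem{Ma} A. Majda, The stability of multi-dimensional shock fronts, and The existence of multi-dimensional shock fronts, \emph{Mem. Amer. Math. Soc.} 275 and 281, 1983.

\bibitem{Me} G. M\'etivier, Stability of multidimensional shocks, in \emph{Advances in the Theory of Shock Waves}, Birkh\"auser, 2001, 25--103.

\bibitem{OS} M. Ohnawa and M. Suzuki, Asymptotic stability of transonic steady nozzle flows, arXiv:2610.33951.

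\bibitem{QWYZ} P. Qu, J. Wang, H. Yu and X. Zhang, On the well-posedness of periodic strong transonic shocks in divergent nozzles, arXiv:2608.27852.

\bibitem{RXX} J. Rauch, C. Xie and Z. Xin, Global stability of steady transonic Euler shocks in quasi-one-dimensional nozzles, \emph{J. Math. Pures Appl.} 99 (2013), 395--408.

\bibitem{WX} S. Weng and Z. Xin, Existence and stability of cylindrical transonic shock solutions under three dimensional perturbations, 2026.

\bibitem{WY} S. Weng and W. Yang, Stability of steady transonic shocks with constant states in 3D rectangular nozzles under small external forces, arXiv:2610.07586.

\bibitem{XY} Z. Xin and H. Yin, The transonic shock in a nozzle, 2-D and 3-D complete Euler systems, \emph{J. Differential Equations} 245 (2008), 1014--1085.

\end{thebibliography}

\end{document}
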